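\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\sg}{\sigma}
\newcommand{\wh}{\widehat}
\newcommand{\ls}{\lesssim}
\newcommand{\ii}{\mathrm i}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Bilinear Hilbert Transforms with Rough Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $n$-dimensional bilinear Hilbert transform
$$
B_\Om(f,g)(x)=\textup{p.v.}\int_{\R^n}f(x-y)\,g(x+y)\,\frac{\Om(y/|y|)}{|y|^n}\,dy,\qquad n\ge2,
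$$
where $\Om$ has mean value zero and no smoothness or parity is assumed. Let $1<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2$. We show that $B_\Om$ maps $L^{p_1}\times L^{p_2}$ to $L^p$ for $p>2/3$ if $\Om$ is bounded, and for $p\ge1$ if $\Om$ is in $L\log L$ or in the Hardy space of the sphere. Both results come from a theorem on modulation invariant $m$-linear singular integrals with $\Om\in L^q$, $q>1$. The proof carries the overall plan of Grafakos, He and Honz\'\i k over to the modulation invariant setting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Calder\'on and Zygmund \cite{CZ} proved that convolution with $\textup{p.v.}\,\Om(y')|y|^{-n}$, where $y'=y/|y|$, is bounded on $L^p(\R^n)$, $1<p<\infty$, whenever $\Om\in L\log L(\Sp^{n-1})$ has mean value zero. Coifman and Weiss \cite{CW} and Connett \cite{Co} enlarged this class to $H^1(\Sp^{n-1})$. Duoandikoetxea and Rubio de Francia \cite{DR} gave a proof for $\Om\in L^q$, $q>1$, based on Fourier transform estimates.

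The theorem has two natural bilinear counterparts. In the first, the kernel lives on $\R^{2n}$ and the two functions are translated independently. This case was resolved by Grafakos, He and Honz\'\i k \cite{GHH}, and their result was sharpened and extended in \cite{HP,GHHP,DS}. In the second, the kernel is the original one of Calder\'on and Zygmund:
\begin{equation}\label{B}
B_\Om(f,g)(x)=\textup{p.v.}\int_{\R^n}f(x-y)\,g(x+y)\,\frac{\Om(y')}{|y|^n}\,dy .
\end{equation}
For $n=1$ this is the bilinear Hilbert transform, which Lacey and Thiele \cite{LT1,LT2} bounded from $L^{p_1}\times L^{p_2}$ to $L^p$ for $p>2/3$. Their theorem was extended to more functions by Muscalu, Tao and Thiele \cite{MTT}. For smooth kernels in higher dimensions see Demeter and Thiele \cite{DT} and Fraccaroli, Saari and Thiele \cite{FST}. The closest results on kernels of low regularity are recent. Becker and Durcik \cite{BD} estimated the shifted bilinear Hilbert transform on the line and deduced, among other things, that any H\"older continuity of the kernel suffices when $p\ge1$. Lin and Slav\'ikov\'a \cite{LS} treated rough homogeneous kernels for a different operator, the twisted paraproduct.

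If $\Om$ is odd and $p\ge1$, the method of rotations reduces \eqref{B} to the case $n=1$. For even $\Om$ the linear proof factors the multiplier through the Riesz transforms. That step is unavailable here, since a product of bounded bilinear multipliers need not be a bounded bilinear multiplier. Indeed, $\operatorname{sgn}(\xi_1-\eta_1)\operatorname{sgn}(\xi_2-\eta_2)$ satisfies no $L^p$ estimates \cite{MPTT}. To our knowledge, it has been an open question whether $B_\Om$ obeys any $L^p$ estimate for a general bounded even $\Om$ of mean value zero, in any dimension $n\ge2$.

We answer this question for a wider class of operators. Let $m\ge2$, $n\ge1$ and $N=(m-1)n\ge2$. Let $A_1,\dots,A_m:\R^N\to\R^n$ be linear maps, put $A_0=0$, and assume that
\begin{equation}\label{nd}
(x,y)\mapsto(x-A_iy)_{0\le i\le m,\ i\ne l}\quad\text{is invertible on $\R^{mn}$ for each } l=0,\dots,m.
\end{equation}
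For Schwartz functions on $\R^n$ define
$$
T_\Om(f_1,\dots,f_m)(x)=\textup{p.v.}\int_{\R^N}\prod_{i=1}^mf_i(x-A_iy)\,\frac{\Om(y')}{|y|^N}\,dy .
$$
For $m=2$, condition \eqref{nd} says that $A_1$, $A_2$ and $A_1-A_2$ are invertible, so $B_\Om$ is included. Another example is the trilinear operator on the line with integrand $f_1(x-y_1)f_2(x-y_2)f_3(x-y_1-y_2)$. Our main theorem reads as follows.

\begin{theorem}\label{main}
Assume \eqref{nd}. Let $1<q\le\infty$ and let $\Om\in L^q(\Sp^{N-1})$ have mean value zero. Let $1<p_1,\dots,p_m<\infty$ and $1/p=\sum_i1/p_i$, and suppose that
\begin{equation}\label{range}
\sum_{i\in S}\frac1{p_i}<\frac1q+\frac{\min(\#S,\ m-\frac12)}{q'}\qquad\text{for all nonempty } S\subset\{1,\dots,m\}.
\end{equation}
Then
$$
\|T_\Om(f_1,\dots,f_m)\|_p\le C\|\Om\|_q\prod_{i=1}^m\|f_i\|_{p_i}.
$$
\end{theorem}

Condition \eqref{range} always holds if $p\ge1$. For $m=2$ it reads $1/p<1+1/(2q')$. For $q=\infty$ it reads $1/p<m-1/2$, which is the restriction obtained for smooth kernels and $n=1$ in \cite{LT2,MTT}. For the operator \eqref{B} we also reach the kernel class of the linear theory.

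\begin{theorem}\label{hardy}
Let $n\ge2$ and let $\Om$ be a function of mean value zero in $H^1(\Sp^{n-1})$, for instance in $L\log L(\Sp^{n-1})$. Then $B_\Om$ is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$ whenever $1<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2\le1$.
\end{theorem}

We adopt the plan of \cite{GHH}. The kernel is cut into the pieces of \cite{DR}. The resulting operators are shown to decay exponentially at one point and to grow slowly elsewhere, and the two bounds are interpolated. The key idea of \cite{GHH} is that a symbol which is small in $L^\infty$ and bounded in $L^2$ yields a small bilinear operator. To see this one expands in tensor products, sorts the coefficients by size, and uses orthogonality to count the large ones.

For \eqref{B} that principle is false as it stands. A bump function times $e^{\ii\la|y|^2}$ has a small Fourier transform, yet $f=g=e^{-\ii\la|x|^2/2}$ cancels its oscillation. We therefore pass to the differenced kernels $\kappa(y+h)\overline{\kappa(y)}$, whose Fourier transforms decay because of homogeneity. This handles one scale. To add up the scales we sort and count wave packet coefficients. The decay is then obtained in terms of the largest of $m+1$ counts, and slow growth in terms of the smallest.

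Several other ingredients are borrowed. The differencing step is that of Gowers \cite{Go}, which was applied to kernels of forms like \eqref{B} in \cite{CMP}. Trees, sizes and exceptional sets come from \cite{LT1,LT2,MTT}; see \cite{PT} for tree selection in $\R^n$. The fact that shifts cost only logarithms appears in \cite{Mu} for paraproducts and in \cite{BD} for the bilinear Hilbert transform.

A few words on notation. We write $X\ls Y$ if $X\le CY$, with $C$ depending only on $m$, $n$, the $A_i$ and the exponents involved. The letter $\de$ stands for a small positive constant that may change from line to line, and $M$ for an exponent that may be taken as large as we wish. A cube $I$ has center $c(I)$ and side $\ell(I)$, and $\chi_I(x)=(1+\dist(x,I)/\ell(I))^{-1}$. The uncentered maximal operator over cubes is $\cM$, and $\wh f(\xi)=\int f(x)e^{-2\pi\ii x\cdot\xi}dx$.

\section{Fourier transforms of the differenced kernels}

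Fix a smooth radial function $\beta$ on $\R^N$, supported in $1/2\le|y|\le2$, with $\sum_k\beta(2^{-k}y)=1$ for $y\neq0$. Let $\wh{\psi_j}=\beta(2^{-j}\cdot)$ and set
$$
K^0(y)=\beta(y)\frac{\Om(y')}{|y|^N},\qquad K_j^0=K^0*\psi_j,\qquad K_j^k=2^{-kN}K_j^0(2^{-k}\cdot).
$$
Let $T_j$ be the operator obtained from $T_\Om$ by using the kernel $\sum_{|k|\le k_0}K_j^k$. No bound below depends on $k_0$. For $\kappa\in L^1(\R^N)$ we write
$$
\Lambda_\kappa(f_0,\dots,f_m)=\iint\prod_{i=0}^mf_i(x-A_iy)\,\kappa(y)\,dy\,dx,\qquad \kappa_h(y)=\kappa(y+h)\overline{\kappa(y)}.
$$
When $j\ge0$ we do not assume that $\Om$ has mean value zero. In this case
\begin{equation}\label{kpos}
|K_j^0(y)|\ls\frac{\|\Om\|_\infty}{(1+|y|)^{M}},\quad \int|K_j^0(y)|(1+|y|)\,dy\ls\|\Om\|_1,\quad \|\wh{K_j^0}\|_\infty\ls2^{-j}\|\Om\|_\infty .
\end{equation}
The last bound follows from polar coordinates and $\int_{\Sp^{N-1}}(1+|\theta\cdot\Xi|)^{-2}d\theta\ls|\Xi|^{-1}$. When $j<0$ we do assume mean value zero, and it gives
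\begin{equation}\label{kneg}
|K_j^0(y)|\ls2^j\|\Om\|_1\,2^{jN}(1+2^j|y|)^{-M}.
\end{equation}

On the Fourier side, $\Lambda_\kappa$ is the integral of $\wh\kappa(\Xi)\prod_i\wh{f_i}(\xi_i)$ over
$$
H=\{\xi_0+\dots+\xi_m=0\},\qquad\text{where }\ \Xi=\sum_iA_i^t\xi_i .
$$
The space $\Gamma=\{\xi\in H:\Xi=0\}$ is the annihilator of $\{(x-A_iy)_{i=0}^m\}$. By \eqref{nd} it has dimension $n$, and none of its nonzero elements has a vanishing component. Hence
$$
\Gamma=\{(L_0\zeta,\dots,L_m\zeta):\zeta\in\R^n\}\qquad\text{with all $L_i$ invertible.}
$$

The first lemma is the form of the principle of \cite{GHH} that we need. Here it is quicker to sort the Fourier coefficients of the functions than those of the kernel.

\begin{lemma}\label{count}
Let $\kappa\in L^1\cap L^2$ and $\|g_i\|_1,\|g_i\|_2\le1$. For every $\tau>0$,
$$
\Big|\iint\prod_{i=1}^mg_i(x-A_iy)\,\kappa(y)\,dy\,dx\Big|\ls\tau\|\kappa\|_2+\tau^{-(m-1)/2}\|\wh\kappa\|_4 .
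$$
\end{lemma}

\begin{proof}
We must integrate $\wh\kappa(\Xi)\prod_{i=1}^m\wh{g_i}(\xi_i)$ over $H\cap\{\xi_0=0\}$. On this $N$-dimensional space both $\Xi$ and any $m-1$ of the variables $\xi_1,\dots,\xi_m$ are linear coordinates. By the Cauchy--Schwarz inequality, the region where $|\wh{g_i}(\xi_i)|\le\tau$ for some $i$ contributes $O(\tau\|\kappa\|_2)$. Each set $\{|\wh{g_i}|>\tau\}$ has measure at most $\tau^{-2}$, so the remaining region has measure $O(\tau^{-2(m-1)})$. Since $\prod_i\wh{g_i}(\xi_i)$ has $L^2$ norm $O(1)$, H\"older's inequality with exponents $4,4,2$ finishes the proof.
\end{proof}

\begin{lemma}\label{diff}
Let $j\ge0$, $|\Om|\le1$ and $\kappa=K_j^0$. Then $\int_{\R^N}\|\wh{\kappa_h}\|_4^4\,dh\ls2^{-\de j}$.
\end{lemma}

\begin{proof}
Let $\la=2^{j/N}$. By \eqref{kpos} we have $\|\wh{\kappa_h}\|_\infty+\|\wh{\kappa_h}\|_2\ls1$. For fixed $\Xi$, Plancherel's theorem in $h$ gives
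$$
\int|\wh{\kappa_h}(\Xi)|^2dh=\int|\wh\kappa(\eta)|^2|\wh\kappa(\eta-\Xi)|^2d\eta\ls2^{-2j}.
$$
So the frequencies $|\Xi|\le\la$ contribute $O(2^{-j})$. For the others put
$$
G(h)=\sup_{|\Xi|\ge\la}\big|\wh{(K^0)_h}(\Xi)\big| .
$$
Since $\psi_j$ is even, $|\wh{\kappa_h}(\Xi)|\le(G*|\psi_j|*|\psi_j|)(h)$ for $|\Xi|\ge\la$. It is therefore enough to show that $\|G\|_1\ls\la^{-\de}$. The function $G$ is bounded and vanishes for $|h|>4$. We claim that
\begin{equation}\label{G}
G(h)\ls\ep+\ep^{-C}\la^{-1/2}\qquad\text{if } 0<\ep<1 \text{ and } \ep\le|h|\le4 .
\end{equation}
Taking for $\ep$ a small negative power of $\la$ then proves the lemma.

Fix $h$ and $\Xi$. In the integral defining $\wh{(K^0)_h}(\Xi)$, insert smooth cutoffs that restrict $y$ to
$$
\dist(y,\R h)\ge\ep,\qquad|\Xi\cdot(2y+h)|\ge\ep|\Xi| .
$$
As $N\ge2$, the error is $O(\ep)$. Write $y=y_1e+y_2\vartheta$, where $e=h/|h|$, $y_2>0$, and $\vartheta$ is a unit vector orthogonal to $e$. For fixed $\vartheta$ use the coordinates
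$$
u=\frac{y_1}{y_2},\quad v=\frac{y_1+|h|}{y_2},\qquad\text{so that}\qquad y=\frac{|h|}{v-u}\,(ue+\vartheta).
$$
Then $\Om(y')$ depends only on $u$, and $\Om((y+h)')$ only on $v$. The integral in $(y_1,y_2)$ becomes
$$
\iint\overline{a(u)}\,a(v)\,e^{-2\pi\ii\phi(u,v)}\,b(u,v)\,du\,dv,\qquad|a|\le1,\quad\phi=\Xi\cdot y .
$$
The amplitude $b$ is supported where $|u|,|v|\ls1/\ep$ and $v-u\ge\ep/2$. Near this set, each derivative of $b$ and of $\phi/|\Xi|$ is bounded by a power of $1/\ep$. A computation gives
$$
\partial_u\partial_v\phi=-|h|\,\frac{(u+v)\,\Xi\cdot e+2\,\Xi\cdot\vartheta}{(v-u)^3}=-\frac{y_2^2}{|h|^2}\,\Xi\cdot(2y+h).
$$
Thus a smooth partition of unity splits $b$ into $O(\ep^{-C})$ pieces, each supported in a square on which $|\partial_u\partial_v\phi|\gtrsim\ep^3|\Xi|$. For each piece we use the $TT^*$ argument of \cite{Ho}. Two integrations by parts in $v$ bound the kernel of $TT^*$ by $C\ep^{-C}(1+|\Xi||u-u'|)^{-2}$. Hence the integral is $O(\ep^{-C}|\Xi|^{-1/2})$, and integration in $\vartheta$ gives \eqref{G}.
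\end{proof}

Together the two lemmas give decay at a single scale.

\begin{prop}\label{single}
For $j\ge0$, $k\in\Z$ and distinct $a,b\in\{0,\dots,m\}$,
$$
|\Lambda_{K_j^k}(f_0,\dots,f_m)|\ls2^{-\de j}\|\Om\|_\infty\|f_a\|_2\|f_b\|_2\prod_{i\ne a,b}\|f_i\|_\infty .
$$
\end{prop}

\begin{proof}
By scaling we take $k=0$ and $|\Om|\le1$, and we write $\kappa=K_j^0$. Suppose first that each $f_i$ is supported in a unit cube $Q_i$ and that $|f_i|\le1$. Let $g_{i,h}(z)=f_i(z-A_ih)\overline{f_i(z)}$. By the Cauchy--Schwarz inequality in $x$,
$$
|\Lambda_\kappa(f_0,\dots,f_m)|^2\le\int\Big|\iint\prod_{i=1}^mg_{i,h}(x-A_iy)\,\kappa_h(y)\,dy\,dx\Big|\,dh .
$$
Only $|h|\ls1$ contributes, because $h\mapsto(A_ih)_i$ is injective. By Lemmas \ref{count} and \ref{diff} the right side is $O(\tau+\tau^{-(m-1)/2}2^{-\de j})$. Optimizing in $\tau$, we obtain
$$
|\Lambda_\kappa|\ls2^{-\de j}\prod_i\|f_i\|_\infty
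$$
for functions supported in the cubes $Q_i$.

Let $D$ be the diameter of $\bigcup_iQ_i$. On the support of the integrand of $\Lambda_\kappa$ we have $|\kappa(y)|\ls(1+D)^{-M}$. Changing variables by \eqref{nd}, with some $l\ne a,b$, gives
$$
|\Lambda_\kappa|\ls(1+D)^{-M}\|f_a\|_1\|f_b\|_1\prod_{i\ne a,b}\|f_i\|_\infty .
$$
Interpolation in $(f_a,f_b)$ yields the claimed bound with the extra factor $(1+D)^{-M/2}$. For general $f_i$ we sum over lattice cubes $Q_0,\dots,Q_m$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Decay at a good point}

For $\al=(\al_1,\dots,\al_m)\in(0,1)^m$ put $\al_0=1-\sum_{i\ge1}\al_i$. Let $\|T\|_\al$ be the best constant in the restricted weak type inequality
$$
t\,\big|\{|T(f_1,\dots,f_m)|>t\}\big|^{\al_1+\dots+\al_m}\le C\prod_{i=1}^m|E_i|^{\al_i},\qquad t>0,\quad|f_i|\le\one_{E_i}.
$$
All sets $E_i$ have positive finite measure. To show that $\|T\|_\al\ls C$, it suffices to find for all $E_0,\dots,E_m$ a set $E_0'\subset E_0$ with $|E_0'|\ge|E_0|/2$ such that
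$$
\Big|\int T(f_1,\dots,f_m)f_0\Big|\le C\prod_{i=0}^m|E_i|^{\al_i}\qquad\text{when }|f_0|\le\one_{E_0'}\text{ and } |f_i|\le\one_{E_i}.
$$
One sees this by taking the level set for $E_0$. This section and the next are devoted to the following estimate.

\begin{prop}\label{good}
Let $\al^*=(\frac1{m+1},\dots,\frac1{m+1})$. Then $\|T_j\|_{\al^*}\ls2^{-\de j}\|\Om\|_\infty$ for $j\ge0$.
\end{prop}

We begin with an expansion that is valid for all $j\in\Z$. From here to the end of Section 5, vectors are measured in the maximum norm. Multiplying the $L_i$ by a common constant, we arrange that $L_i[-1,1]^n\subset(-\frac12,\frac12)^n$. Let $\Phi$ be a tensor product of real smooth bumps, supported in $[-1,1]^n$, with $\sum_{\nu\in\Z^n}\Phi(\cdot-\nu)^2=1$.

A \emph{tile} is a pair $P=(I_P,\om_P)$ of dyadic cubes in $\R^n$ with $\ell(I_P)\ell(\om_P)=1$. For $\nu\in\Z^n$ we write $P+\nu=(I_P+\nu\ell(I_P),\om_P)$. Define wave packets by
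$$
\wh{\varphi^i_{I,\om}}(\xi)=e^{-2\pi\ii\xi\cdot c(I)}\,\Phi\Big(\frac{L_i^{-1}\xi-c(\om)}{\ell(\om)}\Big),\qquad\text{so that}\qquad|\varphi^i_{I,\om}|\ls|I|^{-1}\chi_I^M .
$$
Fourier series on cubes of side $\ell(\om)$ show that $f=\sum_{I,\om}|I|\langle f,\varphi^i_{I,\om}\rangle\varphi^i_{I,\om}$, where the sum runs over the tiles of any one scale.

We insert this expansion of each $f_i$ into $\Lambda_{K_j^k}$, at the scale $\ell(\om)=2^{j-k-s_0}$, where $s_0$ is a large fixed integer. This relation defines $k=k(\om)$. The insertion is legitimate for $f_i\in L^1\cap L^\infty$, because cubical partial sums (in $I$, then in $\om$) converge in $L^{m+1}$. Write the frequency cube of the $i$th function as $\om+\gamma_i\ell(\om)$, with $\gamma_i\in\Z^n$ and $\gamma_0=0$.

For $\xi=(L_i\zeta_i)_i\in H$, any $\zeta\in\R^n$ and any $l$, we have
$$
\max_i|\zeta_i-\zeta_0|\ls|\Xi|\ls\max_{i\ne l}|\zeta_i-\zeta| .
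$$
The first inequality holds because $\zeta_i-\zeta_0$ vanishes on $\Gamma$. For the second, subtract $(L_i\zeta)_i$ from $\xi$ and note that any $m$ components determine a point of $H$. On the support of $\wh{K_j^k}$ we have $|\Xi|\approx2^{s_0}\ell(\om)$. So if $s_0$ is large enough, every nonzero term satisfies $|\gamma_i|\ls1$ and
\begin{equation}\label{two}
\text{for each $z\in\R^n$ there are at least two indices $i$ with }|z-\gamma_i|\ge10 .
\end{equation}
We fix one of these finitely many tuples $\gamma$ and put $C_0=20+\max_i|\gamma_i|$. After splitting the scales into finitely many classes, we may assume that distinct side lengths differ by a factor of at least $2C_0$.

Set $\varphi_P^i=\varphi^i_{I_P,\,\om_P+\gamma_i\ell(\om_P)}$. For finitely supported functions $F_0,\dots,F_m$ on the set of tiles define
$$
u_{i,\om}=\sum_{P:\,\om_P=\om}|I_P|F_i(P)\varphi_P^i,\qquad D_j(F_0,\dots,F_m)=\sum_\om\big|\Lambda_{K_j^{k(\om)}}(u_{0,\om},\dots,u_{m,\om})\big| .
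$$
The form $D_j$ is subadditive in each argument, and
\begin{equation}\label{u}
\|u_{i,\om}\|_\infty\ls\sup|F_i|,\qquad\|u_{i,\om}\|_2^2\ls\sum_{P:\,\om_P=\om}|I_P||F_i(P)|^2 .
\end{equation}
We call $F_i$ a \emph{coefficient function} of $f_i$ if it is the restriction of $P\mapsto\langle f_i,\varphi_P^i\rangle$ to a finite set. To estimate $\int T_j(f_1,\dots,f_m)f_0$, it suffices to estimate $D_j$ uniformly over all coefficient functions of $f_0,\dots,f_m$.

We also need a positive majorant of $D_j$. For $\mu=(\mu_1,\dots,\mu_m)\in\Z^{mn}$ put $\mu_0=0$, and for a weight $v\ge0$ on $\Z^{mn}$ let
$$
S_\mu(F_0,\dots,F_m)=\sum_P|I_P|\prod_{i=0}^m|F_i(P+\mu_i)|,\qquad S_v=\sum_\mu v(\mu)S_\mu .
$$
Let $Ay=(A_1y,\dots,A_my)$. Taking absolute values of the wave packets and integrating in $x$, we find that for a fixed large $M$
\begin{equation}\label{w}
D_j\ls S_{w_j},\qquad w_j(\mu)=\int(1+|\mu+2^{j-s_0}Ay|)^{-M}|K_j^0(y)|\,dy .
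\end{equation}
By \eqref{kpos},
\begin{equation}\label{w1}
\sum_\mu(1+2^{-j}|\mu|)\,w_j(\mu)\ls\|\Om\|_1,\qquad j\ge0 .
\end{equation}

Next we group the tiles. The \emph{tree} with top $(J,\zeta)$, where $J$ is a dyadic cube and $\zeta\in\R^n$, is
$$
\cT(J,\zeta)=\{P:\ I_P\subset J,\ |\zeta-c(\om_P)|\le C_0\ell(\om_P)\}.
$$
It involves $O(1)$ cubes $\om$ of each scale. Such a cube is called \emph{$i$-lacunary} if $|\zeta-c(\om)-\gamma_i\ell(\om)|\ge10\ell(\om)$. By \eqref{two}, each $\om$ is $i$-lacunary for at least two indices $i$. Let $\cT_i(J,\zeta)$ consist of the tiles of the tree for which $\om_P$ is $i$-lacunary, and let
$$
\size_i(F)=\sup_{J,\zeta}\Big(\frac1{|J|}\sum_{P\in\cT_i(J,\zeta)}|I_P||F(P)|^2\Big)^{1/2}.
$$
Every tile $P$ lies in $\cT_i(I_P,\zeta)$ for some $\zeta$, so $\sup|F|\le\size_i(F)$.

For $P\in\cT_i(J,\zeta)$, the functions $e^{-2\pi\ii x\cdot L_i\zeta}\varphi_P^i(x)$ are $L^1$-normalized smooth bumps of mean zero adapted to $I_P$, and there are $O(1)$ of them for each cube. The Littlewood--Paley inequality for such bumps (see \cite{FJ,MS}) gives
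\begin{equation}\label{LP}
\Big\|\Big(\sum_{P\in\cT_i(J,\zeta)}|\langle f,\varphi_P^i\rangle|^2\one_{I_P}\Big)^{1/2}\Big\|_r\ls\|f\chi_J^M\|_r,\qquad1<r\le2 .
\end{equation}
The weight $\chi_J^M$ may be inserted because the part of $f$ outside $3J$ has coefficients at most $C\frac{\ell(I_P)}{\ell(J)}|J|^{-1}\int|f|\chi_J^{2M}$. In particular, coefficient functions of $f$ have size $O(\|f\|_\infty)$.

The next lemma sorts the coefficients by size and counts the large ones. It is the tree selection of Lacey and Thiele, and we include a proof adapted to our definitions.

\begin{lemma}\label{sort}
Let $F_i$ be a coefficient function of $f_i\in L^2$. Then $F_i=\sum_\sg F_i^\sg$, where $\sg$ runs over powers of two with $\sg\le2\size_i(F_i)$ and the summands have disjoint supports. Moreover, $\size_i(F_i^\sg)\le\sg$, and the support of $F_i^\sg$ is covered by trees whose tops satisfy $\sum|J|\ls\sg^{-2}\|f_i\|_2^2$.
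\end{lemma}

\begin{proof}
We omit the index $i$ from $F$, $f$ and $\varphi_P$. Assume that $\size_i(F)\le\sg$. By iteration, it suffices to remove trees with $\sum|J|\ls\sg^{-2}\|f\|_2^2$ so that the rest has size at most $\sg/2$.

Write $\ell_P=\ell(\om_P)$ and $c_P=c(\om_P)+\gamma_i\ell_P$. For each of the $2n$ signed coordinate vectors $e$, let $\cT^e(J,\zeta)$ be the set of tiles of $\cT(J,\zeta)$ in the support of $F$ that have not yet been removed and satisfy $e\cdot(c_P-\zeta)\ge10\ell_P$. We treat the vectors $e$ in turn. As long as there is a top with
$$
\sum_{P\in\cT^e(J,\zeta)}|I_P||F(P)|^2\ge\frac{\sg^2|J|}{8n},
$$
we select one for which $e\cdot\zeta$ is maximal, record the set $\cT^e(J,\zeta)$, and remove all of $\cT(J,\zeta)$. The maximum exists by compactness, since $F$ has finite support. When the process ends, the size is at most $\sg/2$.

Fix $e$. Let $\mathcal Q$ be the union of the recorded sets and $B$ the sum of the corresponding $|J|$. For $P\in\mathcal Q$ let $(J_P,\zeta_P)$ be its top. We claim that for $P,P'\in\mathcal Q$
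\begin{equation}\label{sd}
\ell_P<\ell_{P'}\ \text{ and }\ |c_P-c_{P'}|\le3\ell_{P'}\quad\Longrightarrow\quad I_{P'}\cap J_P=\emptyset .
\end{equation}
Indeed, $|\zeta_P-c_P|\le2C_0\ell_P\le\ell_{P'}$, so $|\zeta_P-c_{P'}|\le4\ell_{P'}$. Hence $e\cdot\zeta_P>e\cdot\zeta_{P'}$, and the top of $P$ was selected first. The tile $P'$ satisfies the frequency condition of $\cT(J_P,\zeta_P)$ but was not removed with that tree. So the smaller cube $I_{P'}$ is not contained in $J_P$, which proves \eqref{sd}.

Let $g=\sum_{P\in\mathcal Q}|I_P|F(P)\varphi_P$. Then
$$
\sg^2B\approx\sum_{P\in\mathcal Q}|I_P||F(P)|^2=\langle f,g\rangle\le\|f\|_2\|g\|_2,
$$
and it remains to show that $\|g\|_2^2\ls\sg^2B$. Expand the square. Pairs of tiles of equal scale contribute $O(\sg^2B)$ by Schur's test. If $\ell_P<\ell_{P'}$, then $\langle\varphi_P,\varphi_{P'}\rangle=0$ unless $|c_P-c_{P'}|\le2\ell_{P'}$, and in that case
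$$
|I_P||I_{P'}||\langle\varphi_P,\varphi_{P'}\rangle|\ls\int_{I_{P'}}\chi_{I_P}^M .
$$
For fixed $P$, the cubes $I_{P'}$ that occur lie outside $J_P$ by \eqref{sd}. They also have bounded overlap. Those of different scales are disjoint, again by \eqref{sd}, and each scale allows only $O(1)$ frequency cubes. So these pairs contribute at most
\[
C\sg^2\sum_{P\in\mathcal Q}\int_{\R^n\setminus J_P}\chi_{I_P}^M\ls\sg^2B .\qedhere
\]
\end{proof}

\begin{lemma}\label{tree}
If one of the functions $F_0,\dots,F_m$ is supported in $\cT(J,\zeta)$, then
$$
S_\mu(F_0,\dots,F_m)\ls\log(2+|\mu|)\,|J|\prod_i\size_i(F_i).
$$
\end{lemma}

\begin{proof}
Each scale contributes $O(|J|\prod_i\sup|F_i|)$. This disposes of the $O(\log(2+|\mu|))$ scales with $\ell(I)\le\ell(J)<2|\mu|\ell(I)$. At the other scales all $m+1$ spatial cubes lie in $3J$, which is a union of $3^n$ dyadic cubes. Group the cubes $\om$ according to a pair of lacunary indices. Apply the Cauchy--Schwarz inequality to these two factors and bound the others by their suprema.
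\end{proof}

\section{The deep and the shallow parts}

Lemma \ref{tree} needs a count for only one of the functions, but it gives no decay. We cannot simply insert Proposition \ref{single} into its proof, because near the top of a tree the kernel is spread over a region much larger than $J$. Decay does hold when all the functions are counted at once.

\begin{lemma}\label{forest}
Let $j\ge0$ and $|\Om|\le1$. Suppose that the supports of all of $F_0,\dots,F_m$ are covered by a family of trees with $\sum|J|\le B$. Then
$$
D_j(F_0,\dots,F_m)\ls2^{-\de j}B\prod_i\size_i(F_i).
$$
\end{lemma}

\begin{proof}
Normalize the sizes to be at most one. A tile of $\cT(J,\zeta)$ is \emph{deep} in that tree if $\ell(I_P)\le2^{-2j}\ell(J)$. A tile covered by the family is \emph{shallow} if it is deep in none of its trees. Split each $F_i$ into a shallow part and a deep part.

\emph{The shallow part.} Each tree has at most $2j$ scales that are not deep, so $\sum_{P\text{ shallow}}|I_P|\ls jB$. By Proposition \ref{single} and \eqref{u}, the term in which all functions are shallow is at most
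$$
C2^{-\de j}\sum_\om\|u_{0,\om}\|_2\|u_{1,\om}\|_2\ls j2^{-\de j}B .
$$

\emph{The deep parts.} In every other term some $F_l$ is deep. We distribute its support among the trees. It then suffices to prove the bound $C2^{-\de j}|J|$ when $F_l$ is supported on the deep tiles of one tree $\cT(J,\zeta)$. Split each of the other functions according to whether $I_P\subset3J$ or not.

Suppose that all spatial cubes lie in $3J$. For each $\om$, apply Proposition \ref{single} with two lacunary indices in the roles of $a$ and $b$. By \eqref{u} and the definition of size, the sum over $\om$ is $O(2^{-\de j}|J|)$.

Suppose that one function is supported on cubes outside $3J$. In \eqref{w} only shifts with $|\mu|\gtrsim\ell(J)/\ell(I)$ then occur at the scale $\ell(I)$. By \eqref{w1} this scale contributes $O(|J|\,2^j\ell(I)/\ell(J))$. The sum over $\ell(I)\le2^{-2j}\ell(J)$ is $O(2^{-j}|J|)$.
\end{proof}

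\begin{proof}[Proof of Proposition \ref{good}]
Let $|\Om|\le1$, and let $F_i$ be a coefficient function of $f_i$, where $|f_i|\le\one_{E_i}$ for $0\le i\le m$. Decompose $F_i$ by Lemma \ref{sort} into pieces $F_i^{\sg_i}$ with $\sg_i\ls1$, and put $B_i=\sg_i^{-2}|E_i|$. Lemma \ref{tree} with \eqref{w} and \eqref{w1}, and Lemma \ref{forest}, give respectively
\begin{align*}
D_j(F_0^{\sg_0},\dots,F_m^{\sg_m})&\ls(1+j)\,\big(\min_iB_i\big)\prod_i\sg_i,\\
D_j(F_0^{\sg_0},\dots,F_m^{\sg_m})&\ls2^{-\de j}\,\big(\max_iB_i\big)\prod_i\sg_i .
\end{align*}
Since $(\min_iB_i)^m\max_iB_i\le\prod_iB_i$, a geometric mean of the two bounds is at most
$$
C(1+j)\,2^{-\de j/(m+1)}\prod_{i=0}^m\sg_i^{\frac{m-1}{m+1}}|E_i|^{\frac1{m+1}} .
$$
This is summable over $\sg_i\ls1$, because $m\ge2$.
\end{proof}

\section{Slow growth when $q=1$ or $q=\infty$}

\begin{prop}\label{growth}
Let $\al\in(0,1)^m$.
\begin{enumerate}
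\item[(a)] If $\al_1+\dots+\al_m<1$, then $\|T_j\|_\al\ls(1+j)^C\|\Om\|_1$ for $j\ge0$.
\item[(b)] If $\al_1+\dots+\al_m<m-\frac12$, then $\|T_j\|_\al\ls(1+j)^C\|\Om\|_\infty$ for $j\ge0$, and $\|T_j\|_\al\ls2^j\|\Om\|_1$ for $j<0$.
\end{enumerate}
\end{prop}

Part (a) can be proved one shift at a time. In part (b) the target space need not be normable, so the shifts have to be averaged first. Let $V=A(\R^N)$, and for $R=1,2,4,\dots$ set
$$
v_R(\mu)=R^{-N}(1+\dist(\mu,V))^{-n-1}\one_{|\mu|\le R},\qquad \widetilde F(P)=R^{-n}\sum_{|\nu|\le2R}|F(P+\nu)| .
$$
Let $\rho=2^{\max(j,0)}$. Put $b_j=\|\Om\|_\infty$ for $j\ge0$ and $b_j=2^j\|\Om\|_1$ for $j<0$. By \eqref{kpos} and \eqref{kneg},
$$
2^{-jN}|K_j^0(2^{-j}y)|\ls b_j\,\rho^{-N}(1+|y|/\rho)^{-M}.
$$
As $A$ is injective, it follows from \eqref{w} that
\begin{equation}\label{w2}
w_j(\mu)\ls\frac{b_j\,\rho^{-N}}{(1+\dist(\mu,V))^{n+1}(1+|\mu|/\rho)^{N+1}}\ls b_j\sum_{R\ge\rho}\frac\rho R\,v_R(\mu).
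\end{equation}

We regard $S_{v_R}$ as a sum over tuples $(P_0,\dots,P_m)$ of tiles with a common frequency cube, where $P_i=P_0+\mu_i$. If one tile $P_l$ moves and the others stay fixed, then $\mu$ moves parallel to an $n$-dimensional subspace. By \eqref{nd} this subspace meets $V$ only at the origin. Therefore
\begin{equation}\label{marg}
\sum_{P_l}v_R(\mu)\ls R^{-N}=R^{-(m-1)n}\quad\text{for each }l,\qquad\text{and}\qquad\sum_\mu v_R(\mu)\ls1 .
\end{equation}

We need three lemmas. The first is a tree estimate in which $m-1$ of the functions enter only through their averages.

\begin{lemma}\label{tree2}
Let $a\ne b$, and suppose that $F_a$ is supported in $\cT(J,\zeta)$. Then
$$
S_{v_R}(F_0,\dots,F_m)\ls\log(2R)\,|J|\,\size_a(F_a)\size_b(F_b)\prod_{i\ne a,b}\size_i(\widetilde F_i).
$$
\end{lemma}

\begin{proof}
Put $W=\prod_{i\ne a,b}\widetilde F_i$. Summing first in $P_b$, we get from \eqref{marg}
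\begin{equation}\label{W}
\sum_{(P_i)_{i\ne a}}v_R(\mu)\prod_{i\ne a,b}|F_i(P_i)|\ls W(P_a),
\end{equation}
and the same holds with $a$ and $b$ interchanged. So each scale contributes at most $C|J|\sup|F_a|\sup|F_b|\sup W$. This disposes of the $O(\log(2R))$ scales with $2R\ell(I)>\ell(J)$. At the other scales all spatial cubes lie in $3J$.

Consider the cubes $\om$ that are both $a$-lacunary and $b$-lacunary. By the Cauchy--Schwarz inequality and \eqref{W}, they contribute at most
$$
C\Big(\sum_P|I_P||F_a(P)|^2W(P)\Big)^{1/2}\Big(\sum_P|I_P||F_b(P)|^2W(P)\Big)^{1/2},
$$
where $\om_P$ is such a cube and $I_P\subset3J$. Bounding $W$ by its supremum gives the required estimate.

If $\om$ is not $b$-lacunary, we bound $F_b$ by its supremum, and \eqref{W} leaves $\sum_P|I_P||F_a(P)|W(P)$. Two of the $m$ factors in this sum are lacunary, so we conclude as in Lemma \ref{tree}. The case in which $\om$ is not $a$-lacunary is symmetric.
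\end{proof}

Let $I^{(R)}$ denote the dyadic ancestor of $I$ with side $R\ell(I)$.

\begin{lemma}\label{size}
Let $|f|\le\one_E$, and let $F$ be a coefficient function of $f$ for the index $i$.
\begin{enumerate}
\item[(a)] If $d\ge1$ and $f$ vanishes on $2^dI_P$ for every $P$ in the support of $F$, then $\size_i(F)\ls2^{-Md}$.
\item[(b)] Let $1<r\le2$. If $I_P^{(R)}$ meets $\{\cM\one_E\le\la\}$ for every $P$ in the support of $F$, then $\size_i(\widetilde F)\ls\log(2R)\,\la^{1/r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given a top $(J,\zeta)$, apply \eqref{LP} with $r=2$ to the maximal cubes among the $I_P\subset J$ with $F(P)\ne0$, and add the squares.

(b) For every top $(J,\zeta)$ we have
\begin{equation}\label{coarse}
\Big\|\Big(\sum_{P\in\cT_i(J,\zeta),\ R\ell(I_P)\le\ell(J)}|F(P)|^2\one_{I_P}\Big)^{1/2}\Big\|_r\ls(\la|J|)^{1/r}.
\end{equation}
Indeed, if the sum is not zero, then $J$ meets $\{\cM\one_E\le\la\}$, and \eqref{LP} applies. Keeping a single $\om$, with $\ell(J)=R/\ell(\om)$ and a suitable $\zeta$, we deduce that $\sup\widetilde F\ls\la^{1/r}$.

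Now fix a top $(J,\zeta)$. If $I\subset J$ and $2R\ell(I)\le\ell(J)$, then
$$
\widetilde F(I,\om)\ls\cM\Big(\sum_{I'\subset3J}|F(I',\om)|\one_{I'}\Big)\quad\text{on }I .
$$
For these scales we use the Fefferman--Stein inequality in $L^r(\ell^2)$, followed by \eqref{coarse} for the dyadic cubes that make up $3J$. For the remaining $O(\log(2R))$ scales we use the bound on $\sup\widetilde F$. The result is
$$
\Big\|\Big(\sum_{P\in\cT_i(J,\zeta)}\widetilde F(P)^2\one_{I_P}\Big)^{1/2}\Big\|_r\ls\log(2R)\,(\la|J|)^{1/r}.
$$
Finally we apply, for each fixed $\zeta$, the John--Nirenberg inequality for sequences \cite{FJ,MS}. It states that the quantities $\sup_J|J|^{-1/r}\|(\sum_{I\subset J}|c_I|^2\one_I)^{1/2}\|_r$, taken over dyadic cubes, are comparable for any two values of $r\in(0,\infty)$.
\end{proof}

\begin{lemma}\label{major}
Let $|E_b|=\max_i|E_i|$, $\la_i=|E_i|/|E_b|$, $a\ne b$ and $0<\ep<1$. Let either $S=S_\mu$ and $L=\log_2(2+|\mu|)$, or $S=S_{v_R}$ and $L=\log_2(2R)$. There is a set $E_b'\subset E_b$ with $|E_b'|=|E_b|/2$ such that
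$$
S(F_0,\dots,F_m)\ls L^C|E_b|\Big(\la_a^{1/2}\prod_{i\ne a,b}\la_i\Big)^{1-\ep}
$$
whenever the $F_i$ are coefficient functions of $f_i$ with $|f_i|\le\one_{E_i}$ and $|f_b|\le\one_{E_b'}$. The set $E_b'$ depends only on $a$, $b$, the sets $E_i$ and, in the first case, $\mu$.
\end{lemma}

\begin{proof}
In the first case put $R=1$ and $L'=L$. In the second put $L'=1$. For $d\ge0$ and a large constant $C_1$ let
$$
U_d=\bigcup_{i\ne a,b}\{\cM\one_{E_i}>C_1L'2^{(n+1)d}\la_i\},\qquad\text{so that}\qquad|U_d|\ls\frac{2^{-(n+1)d}|E_b|}{C_1L'} .
$$
In the first case let $U_d'$ be the union of the dyadic cubes $I$ such that $I+(\mu_i-\mu_b)\ell(I)\subset U_d$ for some $i$. In the second case let $U_d'$ be the union of the cubes $5Q$ over all dyadic $Q\subset U_d$.

In both cases $|U_d'|\ls L'|U_d|$. To see this in the first case, fix a maximal dyadic cube $Q\subset U_d$. The shifted subcubes of $Q$ stay in $3Q$ except at $O(L)$ scales, and each of those scales covers measure $O(|Q|)$. Consequently, if $C_1$ is large, the set $\bigcup_d\{\cM\one_{U_d'}\ge2^{-(d+1)n}\}$ has measure at most $|E_b|/2$. We choose $E_b'$ disjoint from it. Then $f_b$ vanishes on $2^{d+1}I$ whenever $I\subset U_d'$.

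To each tuple $(P_0,\dots,P_m)$ occurring in $S$, assign the least $d\ge0$ such that $I_{P_i}^{(R)}\not\subset U_d$ for all $i\ne a,b$. If $d\ge1$, then $I_{P_b}\subset U_{d-1}'$. Hence
$$
S(F_0,\dots,F_m)\le\sum_{d\ge0}S(F_{0,d},\dots,F_{m,d}).
$$
Here $F_{a,d}=F_a$ and $F_{b,0}=F_b$. For $d\ge1$, $F_{b,d}$ is the restriction of $F_b$ to $\{I_P\subset U_{d-1}'\}$. For $i\ne a,b$, $F_{i,d}$ is the restriction of $F_i$ to $\{I_P^{(R)}\not\subset U_d\}$. By Lemma \ref{size},
$$
\size_b(F_{b,d})\ls2^{-Md},\qquad\size_i(\widetilde F_{i,d})\ls L2^{(n+1)d}\la_i^{1/r}\quad(i\ne a,b).
$$

Decompose each $F_{i,d}$ by Lemma \ref{sort}. The levels satisfy $\sg_i\ls1$ and $\sg_b\ls2^{-Md}$. Let $X$ be the value of $S$ on one tuple of pieces, and let $B_i=\sg_i^{-2}|E_i|$. We first use the trees of index $a$ or $b$, together with $\min(B_a,B_b)\le(B_aB_b)^{1/2}$. In the second case we apply Lemma \ref{tree2}. In the first case we apply Lemma \ref{tree} and note that $|F|\le\widetilde F$ when $R=1$. Either way,
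$$
X\ls L^m\,2^{(n+1)md}\,|E_b|\,\la_a^{1/2}\prod_{i\ne a,b}\la_i^{1/r}.
$$
On the other hand, Lemma \ref{tree} and \eqref{marg} give
$$
X\ls L\prod_i\sg_iB_i^{1/(m+1)}\ls L\,|E_b|\prod_i\sg_i^{1/3}.
$$
Choose $1/r=1-\ep/2$ and take the geometric mean of these bounds with weights $1-\ep/2$ and $\ep/2$. The sum over the levels converges and produces a factor $2^{-M\ep d/6}$. For large $M$ the sum over $d$ converges as well. Since all $\la_i\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
In both parts, $\frac32-m<\al_i<1$ for all $i=0,\dots,m$. Given the sets $E_i$, let $b$ be the index of a largest one and $a$ the index of a largest one among the others. For small $\ep$, depending only on $\al$, the numbers $1-\ep-\al_i$, $i\ne b$, are positive, and their sum $m(1-\ep)-1+\al_b$ is at least $1/2$. Hence $\prod_{i\ne b}\la_i^{1-\ep-\al_i}\le\la_a^{(1-\ep)/2}$. The bound in Lemma \ref{major} is therefore at most
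$$
CL^C\,\Pi,\qquad\text{where }\ \Pi=\prod_{i=0}^m|E_i|^{\al_i}.
$$
This controls the contribution of $f_b\one_{E_b'}$. The contribution of the rest of $f_b$ is an expression of the same kind, with $E_b$ replaced by $E_b\setminus E_b'$ and $\Pi$ replaced by $2^{-\al_b}\Pi$. We repeat this step, choosing $a$ and $b$ anew each time.

(a) We apply the procedure to $S_\mu$ and continue indefinitely. All $\al_i$ are positive, so the bounds decrease geometrically. The remainder tends to zero, since only finitely many tiles are involved. Thus $S_\mu\ls\log^C(2+|\mu|)\,\Pi$ for all $|f_i|\le\one_{E_i}$. Now \eqref{w} and \eqref{w1} give $D_j\ls(1+j)^C\|\Om\|_1\Pi$.

(b) We apply the procedure to $S_{v_R}$. The sets it produces do not depend on $R$. We stop at the first step with $b=0$, which is reached in finitely many steps, and we let $E_0'$ be the set obtained there. At all earlier steps $\al_b>0$. Thus $S_{v_R}\ls\log^C(2R)\,\Pi$ for all $R$, provided that $|f_0|\le\one_{E_0'}$. By \eqref{w} and \eqref{w2}, $D_j\ls b_j\log^C(2\rho)\,\Pi$.
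\end{proof}

\section{Boundedness of $T_\Om$ for kernels in $L^q$}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\|\Om\|_q=1$. Let $\mathcal R$ be the open set of points $\al=(1/p_1,\dots,1/p_m)\in(0,1)^m$ that satisfy \eqref{range}. We claim that for $j\ge0$
\begin{equation}\label{both}
\|T_j\|_\al\ls(1+j)^C\quad(\al\in\mathcal R),\qquad\|T_j\|_{\al^*}\ls2^{-\de j}.
\end{equation}
For $q=\infty$ these are Propositions \ref{growth}(b) and \ref{good}.

Let $q<\infty$ and $\al\in\mathcal R$. By \eqref{range}, both $\sum_{i\ge1}(\al_i-1/q')_+$ and $1/p-(m-\frac12)/q'$ are less than $1/q$. So we can choose $t_1,\dots,t_m$ with
$$
\Big(\al_i-\frac1{q'}\Big)_+<t_i<\al_i,\qquad\frac1p-\frac{m-\frac12}{q'}<\sum_it_i<\frac1q .
$$
The points with coordinates $\al_i'=qt_i$ and $\al_i''=q'(\al_i-t_i)$ satisfy the hypotheses of parts (a) and (b) of Proposition \ref{growth}, respectively, and $\al=\al'/q+\al''/q'$. Let $s'$ and $s''$ be the sums of their $m$ coordinates, and put
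$$
X=(1+j)^C\prod_{i=1}^m|E_i|^{\al_i'},\qquad Y=(1+j)^C\prod_{i=1}^m|E_i|^{\al_i''}.
$$
Split $\Om$ at height $\la$. The large part has $L^1$ norm at most $\la^{1-q}$. Hence for $|f_i|\le\one_{E_i}$,
$$
\big|\{|T_j(f_1,\dots,f_m)|>t\}\big|\ls(\la^{1-q}X/t)^{1/s'}+(\la Y/t)^{1/s''}.
$$
Choose $\la$ so that the two terms agree. Their common value is $(X^{1/q}Y^{1/q'}/t)^p$, which proves the first part of \eqref{both}. The second part follows in the same way, with $\al'=\al''=\al^*$ and with Proposition \ref{good} applied to the bounded part of $\Om$.

Since $\mathcal R$ is open, each $\al\in\mathcal R$ equals $\theta\al^*+(1-\theta)\tilde\al$ for some $\theta\in(0,1)$ and $\tilde\al\in\mathcal R$. Directly from the definition,
$$
\|T_j\|_\al\le\|T_j\|_{\al^*}^\theta\|T_j\|_{\tilde\al}^{1-\theta}.
$$
Using Proposition \ref{growth}(b) for $j<0$, we obtain $\|T_j\|_\al\ls2^{-\de|j|}$ for all $j\in\Z$. This geometric decay implies $\|\sum_jT_j\|_\al\ls1$ for every $\al\in\mathcal R$.

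By the multilinear Marcinkiewicz theorem \cite[Section 7.2]{Gr}, restricted weak type bounds with H\"older scaling on an open set of exponents imply strong type bounds on that set. So $\sum_jT_j$ maps $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$, uniformly in $k_0$. Since $K^0$ has mean zero, $\sum_jK_j^0$ converges to $K^0$ in $L^1$. Thus $\sum_jT_j$ has kernel $\Om(y')|y|^{-N}\sum_{|k|\le k_0}\beta(2^{-k}y)$. On Schwartz functions these operators converge pointwise to $T_\Om$ as $k_0\to\infty$, and Fatou's lemma completes the proof.
\end{proof}

\section{Boundedness of $B_\Om$ for kernels in $H^1$}

An \emph{atom} is a function $a$ on $\Sp^{n-1}$ of mean value zero, supported in a cap $\{|\theta-\theta_0|\le r\}$ with $0<r\le2$, such that $|a|\le r^{1-n}$. The functions of mean value zero in $H^1(\Sp^{n-1})$ are the sums $\sum_\nu c_\nu a_\nu$ of atoms with $\sum_\nu|c_\nu|<\infty$. They include all functions of mean value zero in $L\log L$; see \cite{CW,Co}.

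\begin{proof}[Proof of Theorem \ref{hardy}]
For Schwartz functions $f,g$ and fixed $x$, the value $B_\Om(f,g)(x)$ depends continuously on the mean zero function $\Om\in L^1$. As $p\ge1$, it therefore suffices to bound $B_a$ uniformly over atoms. If $r\ge1/2$, then $\|a\|_\infty\ls1$ and Theorem \ref{main} applies.

Let $r<1/2$. Let $D$ be the linear map that fixes $\theta_0$ and multiplies the vectors orthogonal to $\theta_0$ by $r$. On the cap we have $1/2\le|D^{-1}\theta|\le2$. If $K(y)=a(y')|y|^{-n}$, then by homogeneity
$$
(\det D)\,K(Dy)=\tilde a(y')|y|^{-n}\qquad\text{with }|\tilde a|\le2^n .
$$
In polar coordinates, the integral of $K$ over $\{1<|D^{-1}y|<2\}$ equals $\log2\int a=0$. So $\tilde a$ has mean value zero. Comparing the truncations $|y|>\ep$ and $|D^{-1}y|>\ep$, we find
$$
B_a(f,g)\circ D=B_{\tilde a}(f\circ D,g\circ D)-c_a\,(fg)\circ D,\qquad c_a=\int_{\Sp^{n-1}}a(\theta)\log|D^{-1}\theta|\,d\theta .
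$$
Here $|c_a|\ls1$. We apply Theorem \ref{main} with $q=\infty$ to the first term and H\"older's inequality to the second. The powers of $\det D$ cancel because $1/p=1/p_1+1/p_2$.
\end{proof}

Two questions are left open by this work.
\begin{itemize}
\item[(a)] We do not claim that \eqref{range} is necessary. For $q<\infty$, what is the exact range of $p<1$?
\item[(b)] The proof of Theorem \ref{hardy} uses the invariance of \eqref{B} under all linear changes of variables. Does the theorem hold for every $T_\Om$ satisfying \eqref{nd}?
\end{itemize}

\end{document}
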